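\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks

\title[Scaling limit of sandpile dynamics]{Sandpile dynamics converge to a fully nonlinear parabolic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the diffusive scaling limit of the Bak--Tang--Wiesenfeld automaton, with topplings of fixed size, in every dimension and for general locally ergodic initial data and forcing. The number of topplings converges uniformly to the unique solution of a fully nonlinear (possibly multi-valued) equation $\partial_tu\in\cF_{t,x}(D^2u)$. The framework includes the randomly driven sandpile started from the empty box, the single-source sandpile, and the explicit scheme for the stochastic sandpile equation at a fixed mesh ratio. For $d\geq2$ we show that the limiting density of the randomly driven sandpile is not governed by a nonlinear diffusion equation $\partial_tX\in\Delta\beta(X)+f$, whatever the graph $\beta$, nor by any other monotone operator in $H^{-1}$.
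\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Self-organized criticality was proposed by Bak, Tang and Wiesenfeld (BTW) \cite{BTW} as a mechanism by which a driven system becomes critical without any tuning. Their example is the following automaton. Each site of a box in $\Z^d$ carries $\eta_k(x)$ grains at time $k$. All sites with at least $2d$ grains topple simultaneously, passing one grain to each neighbour. Grains that leave the box are lost, and new grains $\chi_k$ are added. If $L$ is the lattice Laplacian and $\phi$ the indicator function of the unstable heights, this reads
\begin{equation}\label{automaton}
\eta_{k+1}=\eta_k+L\phi(\eta_k)+\chi_k.
\end{equation}
Since \eqref{automaton} looks like a difference scheme, it was soon suggested \cite{CCGS,BJ,DG} that on large scales the density solves a singular diffusion equation
\begin{equation}\label{spme}
dX_t\in\Delta\beta(X_t)\,dt+f\,dt+B(X_t)\,dW_t,
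\end{equation}
where $\beta$ is a maximal monotone graph. These equations now have a substantial theory, much of it based on monotonicity in $H^{-1}$ and on stochastic variational inequalities (SVIs), see e.g.\ \cite{BDR,G,GR,N}. Gess, R\"ockner and Wu \cite{GRW}, whose paper is our starting point, carried the SVI approach over to general measure spaces.

This theory takes \eqref{spme} as given. The problem of deriving it from \eqref{automaton} was taken up by Ba\v{n}as, Gess and Neu{\ss} \cite{BGN}. They proved convergence for the weakly driven Zhang model and for the unforced BTW model, in dimension one, under the condition that the amount moved in a toppling tends to zero. Earlier, singular diffusions had been derived for certain reversible particle systems \cite{CGST}. In the BTW model itself a toppling moves an amount comparable to the threshold, and the heights keep oscillating on the scale of the lattice.

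The purpose of this paper is to find the limit of \eqref{automaton} without changing the toppling rule. The appropriate unknown is the odometer $u_k=\sum_{j<k}\phi(\eta_j)$. In a box of side $N$, we prove that $N^{-2}u_{N^2t}(Nx)$ and the density converge to the unique solution of
\begin{equation}\label{limit}
\left\{\begin{aligned}
&\partial_tu\in\cF_{t,x}(D^2u),\qquad X=g+\Delta u,&&\text{in }(0,T)\times(0,1)^d,\\
&u=0&&\text{on the parabolic boundary}
\end{aligned}\right.
\end{equation}
(Theorem \ref{main}). Here $g(t,x)$ is the mean amount of sand supplied near $x$ up to time $t$, and $\cF_{t,x}$ is determined by the local law of this supply. We need only that this law is ergodic, that the supply changes slowly, and a moment bound.

Equation \eqref{limit} would have the form \eqref{spme} if $\cF_{t,x}(M)$ were a function of $g+\operatorname{tr}M$. Theorem \ref{negative} shows that this fails for every $d\geq2$, and that the failure is visible in the solutions. No graph $\beta$ describes the sandpile started from the empty box and driven by random additions. Moreover, the limit violates the Lipschitz estimate in $H^{-1}$ which holds for every monotone drift.

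The closest earlier results concern the final state of a sandpile. Pegden and Smart \cite{PS} proved that the stabilized single-source sandpile has a scaling limit, described by an elliptic obstacle problem. Bou-Rabee \cite{BR} did the same for stationary ergodic initial data. For $d=2$, Levine, Pegden and Smart \cite{LPS1,LPS2} found that the elliptic operator of \cite{PS} is strongly anisotropic. Theorem \ref{main} is the time-dependent counterpart of \cite{PS,BR}. The parallel dynamics has been studied through its activity \cite{BCFV,Le}, through comparison of odometers \cite{BR2}, and on the ballistic scale for explosive backgrounds \cite{BR3}. To our knowledge, the limit \eqref{limit} has not been established before.

The proof uses no information on invariant measures. We define $\cF(M)$ through the upper long-time toppling rate of the automaton on $\Z^d$, started from an odometer with Hessian $M$. Suppose that a paraboloid with Hessian larger than $M$ rises at speed $v$ and touches the limit $u$ strictly from below. By the Aleksandrov--Bakelman--Pucci (ABP) estimate, its tilts touch the discrete odometer at a positive fraction of all points. At each of these points the comparison principle bounds the toppling rate by $v$. So the bound holds with positive probability, and by ergodicity it holds surely. The use of contact sets in homogenization comes from \cite{CSW,AS,LS} and was brought to sandpiles in \cite{BR}. Comparison after adding integer affine functions is taken from \cite{PS}.

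We do not treat the Zhang rule, which has no comparison principle, or the space-time white noise scaling of \cite{BGN}, which violates our moment bound. Theorem \ref{negative} makes no claim about these regimes.

Section \ref{prelim} fixes notation and constructs $\cF$. Section \ref{results} contains the assumptions, the two theorems and their proofs. Section \ref{applications} gives applications. Three technical lemmas are proved in the Appendix.

\section{Preliminaries and notations}\label{prelim}

\subsection{Toppling rules and odometers}

Let $\cO=(0,1)^d$, $Q=(0,T)\times\cO$, $\Lambda_N=\{1,\dots,N-1\}^d$ and $Q_N=\{0,\dots,\lceil TN^2\rceil\}\times\Lambda_N$. Put
\[
Lw(x)=\sum_{y\sim x}\big(w(y)-w(x)\big),\qquad P=I+\frac1{2d}L.
\]
For a symmetric matrix $M$ let $q_M(x)=\frac12x\cdot Mx$. We write $M<M'$ if $M'-M$ is positive definite. The positive constants $c,C$ do not depend on $N$ and may change between lines.

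The two main toppling rules are
\[
\phi_{\rm BTW}(r)=\one_{\{r\geq2d-\frac12\}},\qquad
\phi_{\max}(r)=\Big\lfloor\frac{(r+\frac12)^+}{2d}\Big\rfloor .
\]
For integer heights, an unstable site topples once under the first rule, and as often as it can under the second. Throughout we assume:

\medskip
\textbf{(R)} $\phi:\R\to\Z$ is nondecreasing, $\phi(0)=0$, and $\phi(r+2d)\leq\phi(r)+1$ for all $r$. Either $\phi$ is bounded or $\phi=\phi_{\max}$.
\medskip

Let $J$ be the set of integer translates of the discontinuity points of $\phi$. It is finite modulo $1$. We run \eqref{automaton} on $\Lambda_N$, with $\phi(\eta_k)$ set to zero outside $\Lambda_N$. In terms of the \emph{input} $\xi_k=\eta_0+\sum_{j<k}\chi_j$, we have $\eta_k=\xi_k+Lu_k$ and
\begin{equation}\label{recursion}
u_0=0,\qquad u_{k+1}=\cT_{\xi_k}u_k\ \text{ in }\Lambda_N,\qquad u_k=0\ \text{ outside }\Lambda_N,
\end{equation}
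where $\cT_\omega w(x):=w(x)+\phi(\omega(x)+Lw(x))$.

\begin{lemma}\label{comparison}
Let $w,w'$ be integer-valued. If $w\leq w'$ at $x$ and its neighbours, then $\cT_\omega w(x)\leq\cT_\omega w'(x)$. The map $\cT_\omega$ commutes with the addition of integer affine functions. The value $\cT_\omega w(x)$ does not change when $\omega(x)$ moves within a component of $\R\setminus J$.
\end{lemma}

\begin{proof}
Raising $w$ at a neighbour raises $Lw(x)$. Raising $w(x)$ by one changes $\cT_\omega w(x)$ by $1+\phi(r-2d)-\phi(r)\geq0$, where $r=\omega(x)+Lw(x)$. The other statements are immediate.
\end{proof}

\begin{lemma}\label{apriori}
Let $u$ solve \eqref{recursion}, or the same recursion on $\Z^d$. Let $\xi^*(x)=1+\sup_k|\xi_k(x)|$, the supremum being over the times considered. Then
\begin{equation}\label{linear}
Lu_k\geq-C\xi^*,\qquad|u_{k+1}-Pu_k|\leq C\xi^*.
\end{equation}
If $\phi$ is bounded, then also $Lu_k\leq C\xi^*$. Here $C$ depends only on $d$ and $\phi$.
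\end{lemma}

\begin{proof}
Choose $r_0$ with $\phi=\min\phi$ on $(-\infty,r_0]$. We have
\[
Lu_{k+1}\geq Lu_k-2d\big(\phi(\eta_k)-\min\phi\big)=\eta_k-2d\phi(\eta_k)-\xi_k+2d\min\phi .
\]
Where $\eta_k\leq r_0$, this gives $Lu_{k+1}\geq Lu_k$. Elsewhere it gives $Lu_{k+1}\geq-C\xi^*$, since $r-2d\phi(r)$ is bounded below on $[r_0,\infty)$. The first bound follows by induction. For bounded $\phi$ the same argument applies to $-u$. Finally,
\[
u_{k+1}-Pu_k=\phi(\eta_k)-\frac{Lu_k}{2d}=\phi(\eta_k)-\frac{\eta_k}{2d}+\frac{\xi_k}{2d}.
\]
Use the first expression if $\phi$ is bounded. Otherwise use the second, together with $|\phi_{\max}(r)-\frac r{2d}|\leq1+r^-$ and $\eta_k\geq-C\xi^*$.
\end{proof}

\subsection{The activity}

For $\omega\in\R^{\Z^d}$ and a symmetric matrix $M$, define on $\Z^d$
\[
w^M_0=\lceil q_M\rceil,\qquad w^M_{k+1}=\cT_\omega w^M_k,\qquad a^M(x)=\limsup_{k\to\infty}\frac{w^M_k(x)}k .
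\]
Thus $a^M$ is the upper toppling rate of the unforced automaton with initial heights $\omega+L\lceil q_M\rceil$. By Lemma \ref{comparison} it is nondecreasing in $M$.

\begin{lemma}\label{activity}
Let $\nu$ be a stationary ergodic probability measure on $\R^{\Z^d}$ with $\nu(|\omega(0)|)<\infty$. For every $M$ there is a real number $F_\nu(M)$ such that
\[
\inf_{\eps>0}a^{M+\eps I}(x)=F_\nu(M)\qquad\text{for all }x\in\Z^d,\ \nu\text{-a.s.}
\]
The function $F_\nu$ is nondecreasing, and $F_\nu(M)=\inf_{\eps>0}F_\nu(M+\eps I)$.
\end{lemma}

\begin{proof}
The function $U_k=w^M_k-w^M_0$ is the odometer for the input $\omega+L\lceil q_M\rceil$, and $L\lceil q_M\rceil$ is bounded. By \eqref{linear}, with $C$ depending on $M$,
\[
k\min\phi\leq U_k\leq C\sum_{j<k}P^j(1+|\omega|),\qquad U_k\leq PU_k+C(1+|\omega|).
\]
The ergodic theorem for Markov operators \cite{Kre} gives $k^{-1}\sum_{j<k}P^j|\omega|(x)\to\nu(|\omega(0)|)$ a.s. So $a^M$ is bounded by a deterministic constant, and $La^M\geq0$. The decreasing limit $h=\inf_\eps a^{M+\eps I}$ has the same two properties.

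For $y\in\Z^d$ we have $q_{M+\eps I}(\cdot\pm y)\leq q_{M+2\eps I}+C(y,\eps,M)$. By Lemma \ref{comparison}, shifting $\omega$ therefore shifts $h$, so $h$ is a stationary field. Hence $Lh(0)$ has mean zero, and $Lh=0$ a.s. It follows that
\[
\sum_i\nu\big(|h(e_i)-h(0)|^2\big)=-\nu\big(h(0)Lh(0)\big)=0.
\]
So $h$ is constant in $x$, and deterministic by ergodicity. The last two statements follow from the definition.
\end{proof}

We fill in the jumps of $F_\nu$ by setting
\[
\cF_\nu(M):=\Big[\,\sup_{\eps>0}F_\nu(M-\eps I),\ F_\nu(M)\Big].
\]
This graph is monotone in the following sense:
\begin{equation}\label{monotone}
M<M',\quad v\in\cF_\nu(M),\quad v'\in\cF_\nu(M')\qquad\Longrightarrow\qquad v\leq v'.
\end{equation}

\subsection{Some known results}

Let $W^{2,1}_p(Q)$ be the space of functions with one time derivative and two space derivatives in $L^p(Q)$.

\begin{lemma}\label{known}
Let $Y\in W^{2,1}_p(Q)\cap C(\overline Q)$ with $p\geq d+1$.

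(i) If $Y\geq0$ on the parabolic boundary and $\min Y<0$, then the set $\{D^2Y>0,\ \partial_tY<0\}$ has positive measure.

(ii) For a.e.\ $(t,x)\in Q$, with all derivatives taken at $(t,x)$,
\[
Y(t+s,x+y)=Y(t,x)+s\,\partial_tY+y\cdot\nabla Y+q_{D^2Y}(y)+o(|s|+|y|^2).
\]
\end{lemma}

The Krylov--Tso estimate \cite{Tso} bounds $(\max Y^-)^{d+1}$ by a constant times the integral of $|\partial_tY|\det D^2Y$ over $\{D^2Y\geq0,\ \partial_tY\leq0\}$. Applied to $Y+\eps(t+d-|x|^2)$, it gives (i). For (ii) see the appendix of \cite{CFKS}.

\section{Assumptions and main results}\label{results}

For each $N$ let an input $\xi=\xi^N$ on $Q_N$ be given. The inputs are deterministic at this stage. Random inputs are treated sample by sample in Section \ref{applications}. Besides \textbf{(R)} we assume:

\medskip
\textbf{(H1)} For some $p>d+1$, $\ \sup_NN^{-d}\sum_{x\in\Lambda_N}\xi^*(x)^p<\infty$.

\medskip
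\textbf{(H2)} $N^{-d-2}\sum_{k<TN^2}\sum_{x\in\Lambda_N}\min\{1,|\xi_{k+1}(x)-\xi_k(x)|\}\to0$.

\medskip
\textbf{(H3)} There is a measurable family $(\nu_z)_{z\in Q}$ of stationary ergodic probability measures on $\R^{\Z^d}$, with $\nu_z(\omega(0)\in J)=0$ for a.e.\ $z$, such that
\[
N^{-d-2}\sum_{(k,x)\in Q_N}\zeta\Big(\frac k{N^2},\frac xN\Big)\,\psi\big(\xi_k(x+\cdot)\big)\longrightarrow\int_Q\zeta(z)\,\nu_z(\psi)\,dz
\]
for all $\zeta\in C_c(Q)$ and all bounded continuous functions $\psi$ of finitely many coordinates.
\medskip

These conditions involve only the sand that is supplied, not the evolving heights. No continuity in $z$ is required. By \textbf{(H1)} and truncation, $\int_Q\nu_z(|\omega(0)|^p)\,dz<\infty$. So for a.e.\ $z$ we may put
\[
g(z):=\nu_z(\omega(0)),\qquad F_z:=F_{\nu_z},\qquad\cF_z:=\cF_{\nu_z}.
\]

\begin{definition}
A solution to \eqref{limit} is a function $u\in W^{2,1}_{d+1}(Q)\cap C(\overline Q)$ which vanishes on the parabolic boundary and satisfies $\partial_tu(z)\in\cF_z(D^2u(z))$ for a.e.\ $z\in Q$. Its density is $X=g+\Delta u$.
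\end{definition}

Define the rescaled odometer and heights by
\[
u^N(t,x)=N^{-2}u_{\lfloor N^2t\rfloor}(\lfloor Nx\rfloor),\qquad X^N(t,x)=\eta_{\lfloor N^2t\rfloor}(\lfloor Nx\rfloor),
\]
with $\eta_k=0$ outside $\Lambda_N$. Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq1$, and suppose that \textbf{(R)} and \textbf{(H1)}--\textbf{(H3)} hold. Then \eqref{limit} has exactly one solution $u$, and $u\in W^{2,1}_p(Q)$. As $N\to\infty$,
\[
u^N\to u\ \text{ uniformly on }\overline Q,\qquad X^N\to X\ \text{ in the sense of distributions on }Q.
\]
If $\phi$ is bounded, then $X^N\to X$ weakly in $L^p(Q)$.
\end{theorem}

The second theorem concerns the rule $\phi_{\rm BTW}$ with a constant initial height and a \emph{random drive with profile} $f\geq0$. By this we mean that, in each of the first $N^2$ steps, every site $x$ receives an independent Poisson number of grains with mean $N^{-2}f(x/N)$, and that nothing is added afterwards. By Example \ref{poisson}, Theorem \ref{main} applies almost surely for every $T$. The limit is deterministic, and $X_t=\eta_0+(t\wedge1)f+\Delta u(t)$. Since $X$ determines $u$, the density is a strong solution of
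\[
\partial_tX\in\Delta\beta(X)+f\one_{\{t<1\}}
\]
with Dirichlet boundary conditions precisely when $\partial_tu\in\beta(X)$ a.e.

\begin{theorem}\label{negative}
Let $d\geq2$ and $\phi=\phi_{\rm BTW}$.

(i) Let $\eta_0=0$. There is no maximal monotone graph $\beta$ with $0\in\beta(0)$ such that $\partial_tu\in\beta(X)$ a.e.\ on $(0,\infty)\times\cO$ whenever the profile $f$ is a positive multiple of the indicator function of a ball.

(ii) Let $\eta_0=2d-1$, and let $X^\lambda$ be the limiting density for the constant profile $f=\lambda$. There are $c,\lambda_0>0$ such that
\[
\liminf_{t\to\infty}\|X^\lambda_t-X^0_t\|_{H^{-1}}\geq c\,\lambda^{1-1/d}\qquad\text{for }0<\lambda<\lambda_0 .
\]
\end{theorem}

\begin{remark}
Let $A$ be any maximal monotone operator in $H^{-1}$, for instance the subdifferential of one of the energies used in the SVI approach. Solutions of $\partial_tX+AX\ni\lambda\one_{\{t<1\}}$ with a common initial value satisfy $\sup_t\|X^\lambda_t-X^0_t\|_{H^{-1}}\leq\lambda\|1\|_{H^{-1}}$. So (ii) excludes all such operators, including nonlocal and $x$-dependent ones.
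\end{remark}

To prove Theorem \ref{negative}, we need to know that almost all topplings take place on the diffusive time scale.

\begin{proposition}\label{relax}
Let $\phi=\phi_{\rm BTW}$. Suppose that the input is integer-valued, nonnegative, nondecreasing in $k$, constant for $k\geq N^2$, and satisfies \textbf{(H1)} with $T=1$. Then $u_\infty=\lim_ku_k$ is the least nonnegative integer-valued function that vanishes outside $\Lambda_N$ and satisfies $\xi_{N^2}+Lu_\infty\leq2d-1$ in $\Lambda_N$. Moreover,
\begin{equation}\label{relaxbound}
0\leq u_\infty-u_k\leq CN^2t^{\frac1p-\frac1d}+4\qquad\text{for }t\geq1,\ k\geq2tN^2 .
\end{equation}
\end{proposition}

\begin{proof}
The heights stay nonnegative, so $-Lu_k\leq\xi^*$. Testing with $(-L)^{-1}1\leq CN^2$ gives $\sum_xu_k(x)\leq CN^{d+2}$. Hence $u_\infty$ is finite and the final configuration is stable. Any competitor is a fixed point of every $\cT_{\xi_k}$, so it dominates $u_\infty$ by Lemma \ref{comparison}. This is the least action principle of \cite{FLP}.

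By the bound on $\sum_xu_k(x)$, there is a time $k\in[tN^2,2tN^2]$ at which at most $CN^d/t$ sites are unstable. Let $Y=u_\infty-u_k$, and suppose that $\mu:=\max Y\geq4$. For $b\in\Z^d$ with $|b|_\infty\leq\mu/(4dN)$, put on $\{0,\dots,N\}^d$
\[
m=\max_x\big(Y(x)-b\cdot x\big),\qquad Y'(x)=\min\{Y(x),\,b\cdot x+m-1\}.
\]
Then $0\leq Y'\leq Y$, and $Y'<Y$ exactly at the maximizers. At a maximizer $LY'\leq0$, and elsewhere $LY'\leq LY$. If all maximizers were stable at time $k$, then $u_k+Y'$ would contradict the minimality of $u_\infty$. So some maximizer $x$ is unstable. There
\[
Y(x+e_i)-Y(x)\leq b_i\leq Y(x)-Y(x-e_i),\qquad i=1,\dots,d.
\]
A given $x$ thus serves at most $(1-LY(x))^d\leq C\xi^*(x)^d$ vectors $b$, by Lemma \ref{apriori}. Counting the vectors $b$ and using H\"older's inequality,
\[
\Big(\frac\mu{4dN}\Big)^d\leq C\sum_{x\text{ unstable}}\xi^*(x)^d\leq CN^dt^{\frac dp-1}.
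\]
Since $u_k$ is nondecreasing in $k$, this proves \eqref{relaxbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{(Compactness)} By \eqref{linear} and Lemma \ref{compact}, every subsequence has a further subsequence along which the restrictions of $u^N$ to the two parity classes converge uniformly to continuous functions. The two limits agree, because
\[
u_{k-1}+\min\phi\leq u_k\leq u_{k+1}-\min\phi .
\]
So $u^N\to u$ uniformly, where $u\in W^{2,1}_p(Q)\cap C(\overline Q)$ vanishes on the parabolic boundary. We may also assume that $N^{-d}\sum_x\xi^*(x)^p\delta_{x/N}$ converges weakly to a finite measure $\mathfrak m$.

\medskip
\textbf{(Contact points)} Fix a symmetric matrix $M$, $v\in\R$ and $\eps>0$. Put $c_\eps=2+d/(2\eps)$ and
\begin{equation}\label{En}
E_n=\big\{\omega:\ w^{M+\eps I}_j(0)\leq vj+c_\eps\ \text{ for }0\leq j\leq n\big\},\qquad E=\bigcap_nE_n .
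\end{equation}
On $E$ we have $a^{M+\eps I}(0)\leq v$. By Lemma \ref{activity},
\begin{equation}\label{zeroone}
\nu_z(E)>0\quad\Longrightarrow\quad F_z(M)\leq v .
\end{equation}
Call $(k,x)$ \emph{$n$-frozen} if the maps $\cT_{\xi_j}$, $k-n\leq j\leq k$, coincide at all sites $x+y$ with $|y|_\infty\leq n$. Suppose that $(k,x)$ is $n$-frozen and that, for some $b\in\R^d$,
\begin{equation}\label{touch}
u_{k-j}(x+y)\geq u_k(x)+b\cdot y+q_{M+2\eps I}(y)-vj\qquad\text{for }0\leq j\leq n,\ |y|_\infty\leq n .
\end{equation}
We claim that $\xi_k(x+\cdot)\in E_n$. Indeed, $b\cdot y\geq\lfloor b\rfloor\cdot y-|y|_1$ and $\frac\eps2|y|^2-|y|_1\geq-\frac d{2\eps}$. So \eqref{touch} gives
\[
u_{k-j}(x+y)\geq w^{M+\eps I}_0(y)+\lfloor b\rfloor\cdot y+u_k(x)-\Big\lceil vj+1+\frac d{2\eps}\Big\rceil .
\]
Apply the recursion $j$ times to both sides. The result at $y=0$ depends only on the sites with $|y|_1\leq j$. By Lemma \ref{comparison}, with $\omega=\xi_k(x+\cdot)$,
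\[
u_k(x)\geq w^{M+\eps I}_j(0)+u_k(x)-vj-c_\eps ,
\]
which proves the claim.

\medskip
\textbf{(Identification)} We show that for a.e.\ $z_0=(t_0,x_0)\in Q$,
\begin{equation}\label{positive}
D^2u(z_0)>M+2\eps I\ \text{ and }\ \partial_tu(z_0)<v\quad\Longrightarrow\quad\nu_{z_0}(E)>0 .
\end{equation}
Let $B_r=x_0+[-r,r]^d$ and $S_r=[t_0-r^2,t_0]\times B_r$. After removing a null set, we may assume three things: the expansion of Lemma \ref{known} (ii) holds at $z_0$; the averages of $z\mapsto\nu_z(E)$ over $S_r$ tend to $\nu_{z_0}(E)$; and $\sup_rr^{-d}\mathfrak m(B_r)<\infty$.

Suppose that the two inequalities in \eqref{positive} hold. The function
\[
u(t,x)-u(z_0)-\nabla u(z_0)\cdot(x-x_0)-q_{M+2\eps I}(x-x_0)-v(t-t_0)
\]
vanishes at $z_0$. There is $\kappa>0$ such that, for all small $r$, it is at least $2\kappa r^2$ on the parabolic boundary of $S_r$. Let $S^N_r$ be the set of $(k,x)$ with $(k/N^2,x/N)\in S_r$, and on it define
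\[
Y_k(x)=u_k(x)-N\nabla u(z_0)\cdot x-q_{M+2\eps I}(x-Nx_0)-vk .
\]
For large $N$, the minimum of $Y$ lies at least $\kappa r^2N^2$ below its minimum on the parabolic boundary of $S^N_r$. By \eqref{linear}, $|PY_{k-1}-Y_k|\leq C\xi^*$. Let $\cC$ be the contact set of Lemma \ref{abp}. That lemma and H\"older's inequality give
\[
\kappa^{d+1}\leq\frac C{(rN)^{d+2}}\sum_{(k,x)\in\cC}\xi^*(x)^{d+1}
\leq C\Big(\frac{|\cC|}{|S^N_r|}\Big)^{1-\frac{d+1}p}\Big(\frac1{(rN)^d}\sum_{x\in NB_r}\xi^*(x)^p\Big)^{\frac{d+1}p}.
\]
The upper limit of the last bracket is at most $r^{-d}\mathfrak m(B_r)$. Hence
\begin{equation}\label{density}
\liminf_{N\to\infty}|\cC|/|S^N_r|\geq c_0,
\end{equation}
where $c_0>0$ does not depend on $r$.

Fix $n$. Every point of $\cC$ at distance more than $n$ from the parabolic boundary satisfies \eqref{touch}. All but $o(|S^N_r|)$ points of $S^N_r$ are $n$-frozen. This follows from Lemma \ref{comparison} and \textbf{(H2)}, because by \textbf{(H3)} the limiting fraction of points with $\operatorname{dist}(\xi_k(x),J)\leq\delta$ tends to zero with $\delta$. So $\xi_k(x+\cdot)\in E_n$ for all but $o(|S^N_r|)$ points of $\cC$.

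The set $E_n$ depends on finitely many coordinates, and its indicator function is locally constant where none of these lies in $J$. So \textbf{(H3)} extends to $\zeta=\one_{S_r}$ and $\psi=\one_{E_n}$, and \eqref{density} yields
\[
\frac1{|S_r|}\int_{S_r}\nu_z(E_n)\,dz\geq c_0 .
\]
Letting $n\to\infty$ and then $r\to0$ proves \eqref{positive}. Combining \eqref{positive} and \eqref{zeroone} for all rational $M,v,\eps$, we get
\[
\partial_tu(z)\geq\sup_{\eps>0}F_z\big(D^2u(z)-\eps I\big)\qquad\text{for a.e.\ }z .
\]

For the opposite bound, replace $E_n$ by
\[
E_n'=\big\{\omega:\ w^M_j(0)\geq vj-c_\eps\ \text{ for }0\leq j\leq n\big\}.
\]
If $\nu_z(\bigcap_nE_n')>0$, then $F_z(M)\geq v$, since $F_z(M)\geq a^M(0)$ a.s. At an $n$-frozen point, the reverse of \eqref{touch}, with $M-\eps I$ in place of $M+2\eps I$, implies $\xi_k(x+\cdot)\in E_n'$ by the same comparison. Make this replacement in $Y$ as well, and apply Lemma \ref{abp} to $-Y$. This is possible because the second bound in \eqref{linear} is two-sided. We find that $F_z(M)\geq v$ for a.e.\ $z$ with $D^2u(z)<M-\eps I$ and $\partial_tu(z)>v$. Hence
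\[
\partial_tu(z)\leq\inf_{\eps>0}F_z\big(D^2u(z)+\eps I\big)=F_z\big(D^2u(z)\big)\qquad\text{for a.e.\ }z,
\]
and $u$ is a solution to \eqref{limit}.

\medskip
\textbf{(Uniqueness)} Let $u,u'$ be solutions with $u>u'$ somewhere. By Lemma \ref{known} (i), applied to $u'-u$, there is a set of positive measure on which $D^2u<D^2u'$ and $\partial_tu>\partial_tu'$. This contradicts \eqref{monotone}.

\medskip
\textbf{(Convergence)} By uniqueness the whole sequence $u^N$ converges. By \textbf{(H1)} and \textbf{(H3)}, the rescaled inputs converge to $g$ weakly in $L^p(Q)$. Summation by parts in $\eta_k=\xi_k+Lu_k$ gives $X^N\to g+\Delta u$ in the sense of distributions. If $\phi$ is bounded, then $X^N$ is bounded in $L^p(Q)$ by Lemma \ref{apriori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
We fix a typical sample of the Poisson processes in Example \ref{poisson}. By Theorem \ref{main} and \eqref{relaxbound},
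\begin{equation}\label{final}
N^{-2}u_\infty(\lfloor N\cdot\rfloor)\to\bar u:=\lim_{t\to\infty}u(t,\cdot)\qquad\text{uniformly}.
\end{equation}
By Lemma \ref{apriori}, $X_t$ is bounded in $L^2(\cO)$. So it converges weakly to $\bar X=\eta_0+f+\Delta\bar u$ as $t\to\infty$. By \eqref{final}, $\bar X$ is also the weak limit of the final configurations, and in particular $0\leq\bar X\leq2d-1$.

\medskip
\textbf{(Part (i): the final state)} Suppose that such a graph $\beta$ exists, and put $r_c=\sup\{r:0\in\beta(r)\}\in[0,\infty]$. Then $X\geq r_c$ a.e.\ on $\{\partial_tu>0\}$. If $r_c=\infty$, then $u=0$ and $\bar X=f$, which is impossible when $f$ exceeds $2d-1$. So $r_c<\infty$.

For each $\delta>0$, the values of $\beta$ on $[r_c+\delta,\infty)$ are bounded below by a positive constant. Since $\partial_tu\geq0$ is integrable over $(0,\infty)\times\cO$, the set $\{X>r_c+\delta\}$ has finite measure. Hence $\bar X\leq r_c$.

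If $r_c=0$, then $\bar X=0$ and $\bar u=(-\Delta)^{-1}f>0$ in $\cO$. All sites of a given inner cube then topple when $N$ is large. Of two neighbours which both topple, one that is not strictly the last to do so keeps a grain. So $\bar X\geq\frac12$, a contradiction. Thus $0<r_c<\infty$.

Let $B(s)$ be the ball of radius $s$ around the centre of $\cO$. Put $R=\frac14$, and take $f=r_c(R/\rho)^d\one_{B(\rho)}$ with $\rho<R$. There is a radial $C^{1,1}$ function $U$, positive in $B(R)$ and zero outside, with $f+\Delta U=r_c\one_{B(R)}$. In the annulus $\rho<s<R$ its radial derivative is $\frac{r_c}d(s-R^ds^{1-d})$.

We claim that $\bar u=U$. If $u>U$ somewhere, then Lemma \ref{known} (i) gives a set of positive measure on which $\partial_tu>0$ and $X<f+\Delta U\leq r_c$. This is impossible, so $\bar u\leq U$. On the other hand, $\bar u-U$ is superharmonic in $B(R)$ and nonnegative outside $B(R)$. This proves the claim. At radius $s\in(\rho,R)$ in the direction of a unit vector $e$, we therefore have
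\begin{equation}\label{hessian}
D^2\bar u=\frac{r_c}dI+\frac{r_c}d\Big(\frac Rs\Big)^d(d\,e\otimes e-I).
\end{equation}

\medskip
\textbf{(Part (i): the contradiction)} Let $\mathcal H$ be the lattice of traceless symmetric integer matrices. For $H\in\mathcal H$, the function $h_H(x)=q_H(x)-\frac12\sum_iH_{ii}x_i$ is integer-valued and $Lh_H=0$. This symmetry is also used in \cite{LPS1}. The functions $de_ie_j$ for $i<j$ and $de_i^2-1$ for $i<d$ are analytic and linearly independent on the sphere. So we can choose $e$ at which their values are rationally independent. By Kronecker's theorem, the last term in \eqref{hessian} is then dense modulo $\mathcal H$ in the traceless symmetric matrices as $s$ runs through $(0,R)$. We are free to choose $s$ first and then $\rho<s$. Since $d<2d-1$, at least one of the following two cases occurs.

Suppose that $r_c<2d-1$. Let $M_1=\operatorname{diag}(2d-1,0,\dots,0)$. We can arrange that $D^2\bar u(y)<M_1+H$ for some $H\in\mathcal H$ and some point $y$ of the annulus. Then there are a small ball $V$ around $y$ in the annulus and a quadratic polynomial $q$ with Hessian $M_1+H$ such that
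\[
q>0\text{ on }\overline V,\qquad q>\bar u\text{ on }\partial V,\qquad q(y)<\bar u(y).
\]
Adding integer affine functions to $(2d-1)\binom{x_1}2+h_H$, we obtain integer-valued $w^N$ with $Lw^N=2d-1$ and $N^{-2}w^N(\lfloor N\cdot\rfloor)\to q$ uniformly. The input vanishes on $NV$. Replace $u_\infty$ by $\min\{u_\infty,w^N\}$ on $NV$. By \eqref{final}, for large $N$ this changes nothing near the boundary of $NV$, keeps all heights at most $2d-1$, and lowers $u_\infty$ somewhere. This contradicts Proposition \ref{relax}.

Suppose that $r_c>d$. We can arrange that $D^2\bar u(y)>I+H$. The Laplacian of $\lceil|x|^2/2\rceil+h_H$ equals $2d$ at even sites and $0$ at odd sites. By \eqref{final}, for large $N$ we can add an integer affine function so that the result $w^N$ has the following property: the minimum of $u_\infty-w^N$ over a small ball $NV$ is attained only away from the boundary. At an even minimizer, $Lu_\infty\geq Lw^N=2d$. If no minimizer is even, then at an odd one all $2d$ neighbouring values of $u_\infty-w^N$ are larger by at least one, and again $Lu_\infty\geq2d$. In both cases the final configuration is unstable. This proves (i).

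\medskip
\textbf{(Part (ii))} The mechanism is the one behind the tropical curves of \cite{KS}: a defect in the maximal stable state cannot be isolated. Let $\Pi(x)$ be the number of grains added at $x$. These are independent Poisson variables with mean $\lambda\leq1$, and
\begin{equation}\label{defects}
\Pi\leq-Lu_\infty\leq2d-1+\Pi\qquad\text{in }\Lambda_N .
\end{equation}
Call $y$ \emph{flat} if $u_\infty$ is affine on $y+\{-1,0,1\}^d$. Suppose that all sites of a shell $\{|y-x|_\infty=j\}$ are flat. The shell is connected since $d\geq2$, so the same affine function serves all its sites. Hence $\sum_{|y-x|_\infty\leq j}Lu_\infty(y)=0$, and \eqref{defects} gives $\Pi(x)=0$.

Let $\ell=\lceil\lambda^{-1/d}\rceil$, and pack $N[\frac14,\frac34]^d$ with disjoint cubes of side $3\ell$. The central subcube of side $\ell$ receives a grain with probability at least $1-e^{-1}$. In that case the cube contains at least $\ell$ sites that are not flat, one in each shell around the grain. For large $N$ there are therefore at least $c\lambda^{1-1/d}N^d$ such sites. Next to each of them some second difference $\nabla_i\nabla_ju_\infty$ is a nonzero integer.

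Let $\zeta\in C_c^\infty(\cO)$ equal $1$ on $[\frac15,\frac45]^d$, and let $\zeta_N=\zeta(\cdot/N)$. Summation by parts gives
\begin{align*}
c\lambda^{1-\frac1d}N^d&\leq\sum_x\sum_{i,j}|\nabla_i\nabla_j(\zeta_Nu_\infty)|^2=\sum_x|L(\zeta_Nu_\infty)|^2\\
&\leq C\sum_x\big(\zeta_N^2|Lu_\infty|^2+N^{-2}|\nabla u_\infty|^2+N^{-4}u_\infty^2\big).
\end{align*}
By \eqref{defects}, $|Lu_\infty|^2\leq C(-Lu_\infty+\Pi^2)$. Furthermore,
\[
\sum_x\zeta_N^2(-Lu_\infty)\leq CN^{-2}\sum_xu_\infty,\qquad
\sum_x|\nabla u_\infty|^2\leq\sum_xu_\infty(2d-1+\Pi).
\]
Divide by $N^d$, and use \eqref{final} and the law of large numbers. We get
\[
c\lambda^{1-\frac1d}\leq C\big(\lambda+\|\bar u\|_{L^2}+\|\bar u\|_{L^2}^2\big),
\]
with constants independent of $\lambda$. So $\|\bar u\|_{L^2}\geq c\lambda^{1-1/d}$ for small $\lambda$. Since $X^0=2d-1$, Poincar\'e's inequality yields
\[
\liminf_{t\to\infty}\|X^\lambda_t-X^0_t\|_{H^{-1}}\geq\|\lambda+\Delta\bar u\|_{H^{-1}}\geq c\|\bar u\|_{L^2}-C\lambda ,
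\]
which proves (ii).
\end{proof}

\section{Applications}\label{applications}

We give three models to which the scaling limit applies, and then two facts about the operator $\cF$.

\begin{example}[The randomly driven BTW model]\label{poisson}
Let $\phi=\phi_{\rm BTW}$ or $\phi_{\max}$. Let $\eta_0$ be a stationary ergodic integer-valued field with a moment of some order $p>d+1$, for instance $\eta_0=0$. Let $(\Pi_x)$ be independent standard Poisson processes, independent of $\eta_0$. Let $G\geq0$ be bounded, continuous a.e.\ and nondecreasing in $t$, with $G(0,\cdot)=0$. Then Theorem \ref{main} applies almost surely to
\[
\xi_k(x)=\eta_0(x)+\Pi_x\big(G(k/N^2,x/N)\big).
\]
The measure $\nu_z$ is the law of $\eta_0$ plus independent Poisson variables with mean $G(z)$.
\end{example}

\begin{proof}
The family $(\eta_0(x),\Pi_x)$ is ergodic, being the product of an ergodic and an i.i.d.\ family. Also $J=\frac12+\Z$. Apply Lemma \ref{verify} to $\Xi_x=\eta_0(x)+\Pi_x\circ G$.
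\end{proof}

\begin{example}[The explicit scheme at a fixed mesh ratio]
Let $\sigma(r)=\operatorname{sgn}(r)\one_{\{|r|>1\}}$ be the two-sided BTW nonlinearity of \cite{BGN}, and fix $\alpha\in(0,\frac1{2d}]$. Let $W$ be a Wiener process in $C(\overline\cO)$, and let $(B_x)$ be independent Brownian motions, independent of $W$. For $x_0\in C(\overline\cO)$ and $\mu,s\in\R$, consider
\[
Z_{k+1}=Z_k+\alpha L\sigma(Z_k)+\chi_k,\qquad Z_0=x_0(\cdot/N),
\]
where $\chi_k(x)$ is the increment of $\mu t+W(t,x/N)+sB_x(t)$ over $[k/N^2,(k+1)/N^2]$. Suppose that $W(t,y)+sB_0(t)$ has positive variance for a.e.\ $(t,y)$. Then, almost surely, the rescaled $Z$ converges weakly in $L^2(Q)$ to $X=x_0+\mu t+W+\alpha\Delta u$, that is,
\[
dX=\alpha\Delta(\partial_tu)\,dt+\mu\,dt+dW,\qquad\partial_tu\in\cF_{t,y}(D^2u).
\]
Here $\nu_{t,y}$ is the i.i.d.\ Gaussian law with mean $(x_0(y)+\mu t+W(t,y))/\alpha$ and variance $s^2t/\alpha^2$.
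\end{example}

\begin{proof}
The heights $\eta=Z/\alpha$ follow \eqref{automaton} with the rule $\phi(r)=\sigma(\alpha r)$, which satisfies \textbf{(R)}. Condition on $W$ and apply Lemma \ref{verify}. Its assumption on $J$ holds for almost every $W$ by Fubini's theorem.
\end{proof}

\begin{example}[The single-source sandpile]
Place $n$ grains at the origin of $\Z^d$, and topple with the rule $\phi_{\max}$. Then
\[
n^{-2/d}\,u_{\lfloor n^{2/d}t\rfloor}\big(\lfloor n^{1/d}x\rfloor\big)
\]
converges as $n\to\infty$, locally uniformly on $[0,\infty)\times(\R^d\setminus\{0\})$. The limit satisfies $\partial_tu\in\cF_0(D^2u)$ a.e., where $\cF_0$ is the graph for $\omega\equiv0$.
\end{example}

\begin{proof}
No grain travels further than $C_0n^{1/d}$ \cite{LP}. So we may put the source at the centre of $\Lambda_N$, with $N=2\lceil(C_0+1)n^{1/d}\rceil$. Let $h_{k+1}=Ph_k+\xi_0/(2d)$ in $\Lambda_N$, with zero initial and boundary values. By reflection and the local limit theorem \cite{LL}, the rescaled $h_k$ converge locally uniformly away from the source to a smooth function $h$.

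The heights are nonnegative, so $Y=u-h$ satisfies $|Y_{k+1}-PY_k|\leq1$ on all of $\Lambda_N$, and Lemma \ref{compact} applies to $Y$. Its two limits agree, because $u_k$ is nondecreasing in $k$. So every limit point $u$ of the rescaled odometers has $u-h\in W^{2,1}_p(Q)\cap C(\overline Q)$, with zero values on the parabolic boundary. The identification step in the proof of Theorem \ref{main} is local, and gives $\partial_tu\in\cF_0(D^2u)$ a.e. The uniqueness step uses only the regularity of the difference of two solutions, in which $h$ cancels.
\end{proof}

\begin{example}[The empty background]
Let $\phi=\phi_{\rm BTW}$ and $\omega\equiv0$. Let $\Gamma$ be the set of $M$ for which some integer-valued $w\geq q_M$ satisfies $Lw\leq2d-1$. Then
\[
\{M:\ 0\in\cF_0(M)\}=\overline\Gamma .
\]
This is the set which defines the elliptic problem of \cite{PS}. For $d=2$ it is described by an Apollonian circle packing \cite{LPS2}.
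\end{example}

\begin{proof}
If $M\in\Gamma$, then $a^M=0$ by Lemma \ref{comparison}. So $F_0(M-\eps I)=0$ for all $M\in\overline\Gamma$ and $\eps>0$. Conversely, le $F_0(M)=0$, and let $M'<M$ be rational. The heights $Lw^{M'}_k$ are bounded and have a fixed spatial period, so they are eventually periodic in $k$. Since $a^{M'}=0$, they are eventually stable. Hence $M'\in\Gamma$.
\end{proof}

\begin{proposition}
Let $\nu$ be stationary and ergodic, with $\nu(|\omega(0)|^{d+1})<\infty$. For each $M$, almost surely all limit points of $w^M_k(0)/k$ lie in $\cF_\nu(M)$. In particular, the activity exists as a limit for all but countably many matrices on each line $M+\R I$.
\end{proposition}

\begin{proof}
The upper bound is contained in Lemma \ref{activity}. For the lower bound, let $M'+2\eps I<M$ and $v<F_\nu(M')$. Put
\[
Y_j=w^M_j-q_{M'+2\eps I}-vj\qquad\text{for }0\leq j\leq k,\ |x|_\infty\leq\lceil C\sqrt k\,\rceil .
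\]
Since $w^M_j\geq q_M+j\min\phi$, we have $Y\geq0$ on the parabolic boundary if $C$ is large. Define $E_n$ by \eqref{En} with $M'$ in place of $M$, so that $\nu(E_n)\to0$. As in the proof of Theorem \ref{main}, contact points $(j,x)$ at distance more than $n$ from the parabolic boundary satisfy $\omega(x+\cdot)\in E_n$. Lemma \ref{abp}, \eqref{linear} and the ergodic theorem give
\[
\limsup_{k\to\infty}\big(k^{-1}\max Y^-\big)^{d+1}\leq C\,\nu\big((1+|\omega(0)|)^{d+1}\one_{E_n}\big).
\]
Letting $n\to\infty$, we obtain $\liminf_kw^M_k(0)/k\geq v$.
\end{proof}

\section{Appendix}

\subsection{A discrete ABP estimate}

The following is a version of the estimate of Kuo and Trudinger \cite{KT}. Let $S=\{k_0,\dots,k_1\}\times B$, where $B$ is a lattice cube of side $\ell$. Its parabolic boundary $\partial S$ consists of the points with $k=k_0$ or with $x$ on a face of $B$. For $Y:S\to\R$, the \emph{contact set} $\cC$ consists of the points $(k,x)\in S\setminus\partial S$ for which there is $b\in\R^d$ with
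\[
Y_j(y)\geq Y_k(x)+b\cdot(y-x)\qquad\text{for all }(j,y)\in S\text{ with }j\leq k .
\]

\begin{lemma}\label{abp}
Let $\mu=\min_{\partial S}Y-\min_SY$. Then
\[
\mu^{d+1}\leq C\ell^d\sum_{(k,x)\in\cC}\big|PY_{k-1}(x)-Y_k(x)\big|^{d+1},
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
We may assume that $0\in B$, $\min_{\partial S}Y=0$ and $\mu>0$. For $|b|_\infty\leq\mu/(4d\ell)$, put
\[
m_k(b)=\min\Big\{-\frac\mu4,\ \min_{j\leq k,\,y\in B}\big(Y_j(y)-b\cdot y\big)\Big\}.
\]
This is nonincreasing in $k$, with $m_{k_0}(b)=-\mu/4$ and $m_{k_1}(b)\leq-3\mu/4$. If $m_k(b)<m_{k-1}(b)$, then $m_k(b)=Y_k(x)-b\cdot x$ for some $(k,x)\in\cC$. Write $\sigma=PY_{k-1}(x)-Y_k(x)$. Each neighbour $y$ of $x$ satisfies $Y_{k-1}(y)-b\cdot y\geq m_{k-1}(b)$. Averaging over the neighbours gives $m_{k-1}(b)-m_k(b)\leq\sigma$. The same inequalities give
\[
Y_k(x)-Y_{k-1}(x-e_i)\leq b_i\leq Y_{k-1}(x+e_i)-Y_k(x).
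\]
The lengths of these $d$ intervals add up to $2d\sigma$. So the vectors $b$ that lead to $(k,x)$ lie in a set of measure at most $(2\sigma)^d$. Summing the decrements of $m_k(b)$ over $k$ and integrating over $b$, we find
\[
\frac\mu2\Big(\frac\mu{2d\ell}\Big)^d\leq2^d\sum_{\cC}|\sigma|^{d+1}.\qedhere
\]
\end{proof}

\subsection{Compactness}

The parity of $(k,x)$ is that of $k+x_1+\dots+x_d$.

\begin{lemma}\label{compact}
Let $Y_k(x)$ vanish for $k=0$ and for $x\notin\Lambda_N$. Suppose that $|Y_{k+1}-PY_k|\leq C\xi^*$ on $Q_N$, where $\xi^*$ satisfies \textbf{(H1)}. Rescale $Y$ like the odometer. Then every subsequence has a further subsequence along which the restrictions to the two parity classes converge uniformly to functions in $C(\overline Q)$ that vanish on the parabolic boundary. If the two limits agree, they belong to $W^{2,1}_p(Q)$.
\end{lemma}

\begin{proof}
Let $f_k=Y_{k+1}-PY_k$ on $\Lambda_N$. For $A>1$, write $Y=Y'+Y''$, where $Y'$ has the source $f\one_{\{\xi^*\leq A\}}$ and $Y''$ has the remaining source. Lemma \ref{abp}, applied to $\pm Y''$, gives
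\[
N^{-2}\max|Y''|\leq CA^{1-\frac p{d+1}} .
\]
After odd reflection across the faces of the cube, $Y'_k=\sum_{j<k}P^jf'_{k-1-j}$ on $\Z^d$, with $|f'|\leq CA$. In particular $|Y'|\leq CAN^2$. If $j\leq j'$ and $(j,x)$, $(j',x')$ have the same parity, the standard difference estimate for simple random walk \cite{LL} gives
\[
\sum_y\big|P^j(x,y)-P^{j'}(x',y)\big|\leq C\,\frac{|x-x'|+|j-j'|^{1/2}}{(1+j)^{1/2}} .
\]
Summing over $j$, we get
\[
|Y'_k(x)-Y'_{k'}(x')|\leq CAN\big(|x-x'|+|k-k'|^{1/2}\big)
\]
within each parity class. Since $A$ is arbitrary, the Arzel\`a--Ascoli argument proves the first statement.

A common limit $Y$ solves $\partial_tY-\frac1{2d}\Delta Y=f$ in the sense of distributions, where $f\in L^p(Q)$ is a weak limit of the rescaled sources. By odd reflection and the $L^p$ theory of the heat equation, this problem has a solution in $W^{2,1}_p(Q)\subset C(\overline Q)$ with zero initial and boundary values. It equals $Y$ by the maximum principle.
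\end{proof}

\subsection{Verification of the assumptions for random inputs}

\begin{lemma}\label{verify}
Let $(\Xi_x)_{x\in\Z^d}$ be a stationary ergodic family of separable random functions on $[0,T+1]\times\overline\cO$, with $\mathbb E\sup|\Xi_0|^p<\infty$ for some $p>d+1$. Suppose that for a.e.\ $z$, almost surely $\Xi_0$ is continuous at $z$ and $\Xi_0(z)\notin J$. Then the input $\xi_k(x)=\Xi_x(k/N^2,x/N)$ almost surely satisfies \textbf{(H1)}--\textbf{(H3)}, with $\nu_z$ the law of $(\Xi_x(z))_{x\in\Z^d}$.
\end{lemma}

\begin{proof}
The multiparameter ergodic theorem \cite{Kre} gives \textbf{(H1)}. Divide $Q$ into boxes $V$ of diameter at most $\delta$. Let $o(V)$ be the minimum of $1$ and the oscillation of $\Xi_0$ on the $\delta$-neighbourhood of $V$. By dominated convergence,
\[
\gamma(\delta):=\sum_V|V|\,\mathbb E\,o(V)\to0\qquad\text{as }\delta\to0 .
\]
By the ergodic theorem, the upper limit in \textbf{(H2)} is at most $\gamma(\delta)$.

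It suffices to check \textbf{(H3)} for countably many $\zeta$ and countably many bounded Lipschitz $\psi$. On each box, replace the functions $\Xi_x$ by their values at one fixed point. In the limit, this changes both sides of \textbf{(H3)} by at most $C\gamma(\delta)$. After the replacement, the convergence follows from the ergodic theorem. Now let $\delta\to0$ along a sequence.
\end{proof}

\end{document}
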